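\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Cet}{C^*_{\mathrm{et}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}

\title{Removing $r$-Fold Points with Four Extra Coordinates:\\
The Blagojevi\'c--Frick--Ziegler Lower Bound\\ up to an Additive Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
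\maketitle

\begin{abstract}
How large can a simplex be if it has a continuous map to $\R^d$ under which no $r$ pairwise disjoint faces share an image point? For prime powers $r$, the topological Tverberg theorem gives the answer. For the other $r$, and $d>r$, Blagojevi\'c, Frick and Ziegler conjectured that the largest possible dimension is $r(d+1)-2$. The published constructions miss this value by an amount that grows linearly with $d$.

We construct such a map on the simplex of dimension $r(d-3)-1$, for all $d\ge4$ and all $r$ that are not prime powers. Thus the existence half of the conjecture holds once the target is enlarged by four dimensions. For infinitely many of these $r$, including all up to $33$, this determines the least possible target dimension up to an additive error of $4$. We do not obtain the exact value.

The construction comes from a criterion for removing $r$-fold points that needs no metastable hypothesis. If a piecewise-linear map has finite fibres, and a certain linear system attached to each fibre is solvable modulo two prime divisors of $r$, then four more coordinates turn the map into an almost $r$-embedding.
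\end{abstract}

\tableofcontents

\section{Introduction}

Fix an integer $r\ge2$ and a finite simplicial complex $K$, which we identify with its polyhedron. We call a set of $r$ points of $K$ \textbf{separated} if its points lie in $r$ pairwise disjoint simplices. A continuous map $K\to\R^d$ is an \textbf{almost $r$-embedding} if it is constant on no separated set. Let $\Delta_N$ be the $N$-dimensional simplex. The \textbf{topological Tverberg number} $N_r(d)$ is the least $N$ for which there is no almost $r$-embedding $\Delta_N\to\R^d$.

If $r$ is a prime power, then $N_r(d)=(r-1)(d+1)$ \cite{BSS,Oz}. For every other $r$ this formula fails in high dimensions (see Section~\ref{s:background}), and the following replacement has been proposed.

\begin{conjecture}[Blagojevi\'c--Frick--Ziegler {\cite[Conj.~5.5]{BFZ19}}]\label{conj}
If $r$ is not a prime power and $d>r$, then $N_r(d)=r(d+1)-1$.
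\end{conjecture}

The best published lower bound for large $d$ is due to Avvakumov, Karasev and Skopenkov \cite{AKS}:
\begin{equation}\label{eq:aks}
N_r(d)\ \ge\ r(d+1)-1-r\Big\lceil\frac{d+2}{r+1}\Big\rceil .
\end{equation}
We make the error term independent of $d$.

\begin{theorem}\label{thm:main}
If $r$ is not a prime power and $d\ge4$, then there is an almost $r$-embedding $\Delta_{r(d-3)-1}\to\R^d$. In other words, $N_r(d)\ge r(d-3)$.
\end{theorem}

\subsection{A Congruence Criterion for Almost \texorpdfstring{$r$}{r}-Embeddings}

We start from a map that has many $r$-fold points and remove all of them by adding coordinates. The condition under which this works can be checked on each fibre separately.

\begin{definition}
Let $\ell$ be a prime. A map $f\colon K\to\R^d$ is \textbf{$\ell$-solvable} if for every $y\in\R^d$ there is a function $w\colon f^{-1}(y)\to\F_\ell$ such that
\begin{equation}\label{eq:system}
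\sum_{x\in e}w(x)=1\qquad\text{for every separated set } e\subseteq f^{-1}(y).
\end{equation}
\end{definition}

No compatibility between different fibres is required. If $\ell$ divides $r$, then a solution of \eqref{eq:system} cannot be constant on a separated set. So on a single fibre, one extra coordinate with values in $\F_\ell$ does what we want. The next theorem turns such coordinates into continuous real ones.

\begin{theorem}[\textbf{Sufficiency of the Congruence Criterion}]\label{thm:lift}
Let $f\colon K\to\R^d$ be a piecewise-linear map with finite fibres. Suppose that $f$ is $\ell$-solvable for two distinct prime divisors $\ell$ of $r$. Then there is a continuous map $g\colon K\to\R^4$ such that $(f,g)\colon K\to\R^{d+4}$ is an almost $r$-embedding.
\end{theorem}

\begin{remarks}
\begin{enumerate}[(a)]
\item The hypothesis holds automatically if no fibre has more than $r$ points. This is the generic situation in the \emph{$r$-metastable range} $rd\ge(r+1)\dim K+3$ of Mabillard and Wagner \cite{MW16}. Theorem~\ref{thm:lift} allows fibres of any finite size, in which separated sets overlap heavily.
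\item One prime is not enough. The map $t$ below is $\ell$-solvable for all $r$ and $\ell$, while for prime powers $r$ and large $d$ the conclusion of Theorem~\ref{thm:main} is false.
\item Almost $r$-embeddings form an open set, so $g$ can be taken piecewise-linear. The proof does not give an explicit $g$.
\end{enumerate}
\end{remarks}

\subsection{Consequences for Tverberg-Type Problems}

Label the vertices of $\Delta_{rm-1}$ by the pairs $(i,j)\in[m]\times[r]$, and regard $i$ as the colour of $(i,j)$. In barycentric coordinates $x=(x_{ij})$, define
\[
t\colon\Delta_{rm-1}\to\Delta_{m-1}\subseteq\R^{m-1},\qquad t(x)_i=\sum_{j=1}^r x_{ij}.
\]
Let $J_m\subseteq\Delta_{rm-1}$ be the subcomplex of faces with at most one vertex of each colour.

\begin{corollary}\label{cor:colour}
If $r$ is not a prime power, then for every $m\ge1$ there is a continuous map $g\colon\Delta_{rm-1}\to\R^4$ such that $(t,g)\colon\Delta_{rm-1}\to\R^{m+3}$ is an almost $r$-embedding.
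\end{corollary}

\begin{proof}
Let $e\subseteq t^{-1}(y)$ be separated, so that the supports of its $r$ points are pairwise disjoint. If $y_i=0$, no support has a vertex of colour $i$. If $y_i>0$, each of the $r$ supports contains one of the $r$ vertices of colour $i$. Hence each contains exactly one, and exactly one contains $(i,1)$. In particular $e\subseteq J_m$.

The restriction $t|_{J_m}$ is simplicial and injective on simplices, so its fibres are finite. Given $y\in\Delta_{m-1}$, fix $i$ with $y_i>0$. Put $w(x)=1$ if $x_{i1}>0$, and $w(x)=0$ otherwise. By the first paragraph, $w$ solves \eqref{eq:system} for every prime $\ell$. Theorem~\ref{thm:lift} gives $g\colon J_m\to\R^4$ such that $(t,g)$ is an almost $r$-embedding of $J_m$. Extend $g$ continuously to $\Delta_{rm-1}$ in any way. Every separated set on which $t$ is constant lies in $J_m$, so $g$ is not constant on it.
\end{proof}

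Taking $m=d-3$ gives Theorem~\ref{thm:main}.

The upper bound $N_r(d)\le r(d+1)-1$ is known if $r+1$ is a prime power, and also if $2r+1$ is a prime. See Frick and Sober\'on \cite[\S3]{FS}, who derive the second case from \cite{VZ}.\footnote{The erratum in \cite{FS} concerns the argument for general $r$ in Section~5 of that paper. These two cases do not depend on it.} The two conditions cover every $r\le33$ that is not a prime power. Together with Theorem~\ref{thm:main}, they give the following.

\begin{corollary}\label{cor:twosided}
Suppose that $r$ is not a prime power, and that $r+1$ is a prime power or $2r+1$ is a prime. Then
\[
r(d-3)\ \le\ N_r(d)\ \le\ r(d+1)-1\qquad\text{for all }d\ge4 .
\]
The least $d$ for which there is an almost $r$-embedding $\Delta_N\to\R^d$ lies between $\lfloor (N+1)/r\rfloor$ and $\lceil (N+1)/r\rceil+3$.
\end{corollary}

For example, $5982\le N_6(1000)\le6005$, whereas \eqref{eq:aks} gives the lower bound $5141$.

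Corollary~\ref{cor:colour} also decides for which $r$ the Tverberg theorem \emph{with equal coefficients} has a topological version in all dimensions. Sober\'on \cite{Sob} proved that if $m\ge(r-1)c+1$, then every map $g\colon J_m\to\R^c$ that is affine on simplices is constant on a separated set contained in a fibre of $t$. For prime powers $r$, the same holds for continuous $g$ \cite{BFZ14}. For every other $r$ and every $c\ge4$, Corollary~\ref{cor:colour} shows that \emph{no} number of colours suffices for continuous maps.

\subsection{Background and Related Work}\label{s:background}

The topological Tverberg conjecture predicted $N_r(d)=(r-1)(d+1)$ for all $r$. It was proved for primes by B\'ar\'any, Shlosman and Sz\H{u}cs \cite{BSS} and for prime powers by \"Ozaydin \cite{Oz}. \"Ozaydin also showed, by treating one prime at a time, that the equivariant obstruction behind these proofs vanishes for all other $r$. Mabillard and Wagner \cite{MW15} found an $r$-fold Whitney trick that converts this vanishing into the actual removal of $r$-fold points. Frick \cite{Fri} combined their theorem with a reduction of Gromov \cite{Gro} and of Blagojevi\'c, Frick and Ziegler \cite{BFZ14} to obtain counterexamples for $d\ge3r+1$; see also \cite{BFZ19}. The range was extended to $d\ge3r$ in \cite{MW15} and further in \cite{AMSW}. For a survey, see \cite{BS}.

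In \cite{MW16}, Mabillard and Wagner extended their criterion to the $r$-metastable range; see also \cite{Sko} for another proof and a discussion of the original one. The bound \eqref{eq:aks} rests on this extension, and its linear error term comes from the metastable hypothesis.

Our proof resembles that of \cite{MW16}: both reduce the removal of $r$-fold points to a model problem, and solve that problem under an algebraic hypothesis. Their model is a single $r$-tuple of balls, and the metastable hypothesis is what lets them treat the tuples one after another. Our model is a whole fibre with all its separated sets. For this model the Whitney trick is not needed, but \"Ozaydin's argument has to be replaced. We do so by passing to characteristic $\ell$.

Two ideas are borrowed. The projection $t$ underlies the \emph{prismatic maps} of \cite{MW15}. The use of varieties in positive characteristic to produce maps between completed homotopy types goes back to Quillen \cite{Qui} and Friedlander \cite{Fr}, and the assembly of such maps over all primes is due to Sullivan \cite{Sul74}.

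\subsection*{Further Questions}

\begin{enumerate}[(a)]
\item \emph{The Additive Constant.} We use $\R^4=\CC^2$ instead of $\CC$ only in Section~\ref{s:combine}, to make the solutions at different primes compatible. Does Theorem~\ref{thm:lift} hold with $\R^2$? This would give $N_r(d)\ge r(d-1)$, which is still short of Conjecture~\ref{conj}.
\item \emph{The Upper Bound.} We prove nothing new about the inequality $N_r(d)\le r(d+1)-1$; compare \cite[Problem~2.5]{BS}. The first value not covered by Corollary~\ref{cor:twosided} is $r=34$.
\end{enumerate}

\subsection*{Structure of the Paper}

It remains to prove Theorem~\ref{thm:lift}. From now on, $f\colon K\to\R^d$ is a piecewise-linear map with finite fibres, and $r\ge6$. Section~\ref{s:lemmas} states two lemmas and proves the first. Section~\ref{s:combine} deduces the theorem from them, and Section~\ref{s:local} proves the second lemma. The results that we quote from homotopy theory and algebraic geometry are stated in Appendix~\ref{s:tools}.

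\section{Two Lemmas: Reduction and Disjunction at One Prime}\label{s:lemmas}

Choose a subdivision $K'$ of $K$ and a triangulation $L$ of $f(K)$ such that $f\colon K'\to L$ is simplicial. Since the fibres are finite, $f$ is injective on every simplex of $K'$. The \textbf{carrier} of a simplex of $K'$ is the smallest simplex of $K$ that contains it. All simplices are nonempty.

For a simplex $\beta$ of $L$, let $F_\beta$ be the set of simplices of $K'$ that $f$ maps onto $\beta$. An \textbf{edge} of $F_\beta$ is a set of $r$ elements of $F_\beta$ with pairwise disjoint carriers. If $y$ lies in the interior of $\beta$, each element of $F_\beta$ contains exactly one point of $f^{-1}(y)$. This identifies $F_\beta$ with $f^{-1}(y)$, and the edges with the separated sets in that fibre.

If $\alpha$ is a face of $\beta$, each $\tau\in F_\beta$ has a unique face that belongs to $F_\alpha$. This defines maps $\rho_{\beta\alpha}\colon F_\beta\to F_\alpha$, compatible with composition. Passing to a face can only shrink the carrier. Therefore
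\begin{equation}\label{eq:edges}
\rho_{\beta\alpha}\text{ maps every edge of }F_\beta\text{ bijectively onto an edge of }F_\alpha .
\end{equation}

A \textbf{diagram} $D$ is a functor from the face poset of $L$ to topological spaces. It consists of spaces $D_\beta$ and compatible maps $D_\alpha\to D_\beta$ for $\alpha\subseteq\beta$. A \textbf{section} of $D$ is a family of continuous maps $s_\beta\colon\beta\to D_\beta$ such that $s_\beta|_\alpha$ is the composition of $s_\alpha$ with $D_\alpha\to D_\beta$. We write $\Gamma(D)$ for the space of sections.

\begin{definition}
The \textbf{colouring diagrams} $X$ and $Y$ of $f$ are given by
\begin{align*}
X_\beta&=\{c\colon F_\beta\to\CC\phantom{^2}\mid c\text{ is constant on no edge}\},\\
Y_\beta&=\{c\colon F_\beta\to\CC^2\mid c\text{ is constant on no edge}\},
\end{align*}
with the maps $c\mapsto c\circ\rho_{\beta\alpha}$. These are well defined by \eqref{eq:edges}.
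\end{definition}

\begin{lemma}[Reduction Lemma]\label{lem:reduction}
If $Y$ has a section, then there is a continuous map $g\colon K\to\CC^2$ such that $(f,g)$ is an almost $r$-embedding.
\end{lemma}

\begin{proof}
Let $(s_\beta)$ be a section. For a simplex $\tau$ of $K'$, put $\beta=f(\tau)$ and define
\[
g_\tau(x)=s_\beta\big(f(x)\big)(\tau)\qquad(x\in\tau).
\]
This is continuous on $\tau$. If $\sigma$ is a face of $\tau$ and $\alpha=f(\sigma)$, then $\sigma=\rho_{\beta\alpha}(\tau)$. So for $x\in\sigma$ we have
\[
g_\tau(x)=\big(s_\alpha(f(x))\circ\rho_{\beta\alpha}\big)(\tau)=g_\sigma(x).
\]
Hence the maps $g_\tau$ fit together to a continuous map $g$ on $K$.

Let $e$ be a separated set on which $f$ has the constant value $y$, and let $\beta$ contain $y$ in its interior. The values of $g$ on $e$ are the values of $s_\beta(y)\in Y_\beta$ on the corresponding edge of $F_\beta$. They are not all equal.
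\end{proof}

Each of $X_\beta$ and $Y_\beta$ is the complement, in a vector space, of finitely many linear subspaces of real codimension at least $2(r-1)\ge3$. So it is simply connected and has the homotopy type of a finite complex. We may therefore apply $p$-completion $(-)^\wedge_p$ and rationalization $(-)_\Q$ to all spaces of these diagrams; see Appendix~\ref{s:tools}.

\begin{lemma}[Local Disjunction Lemma]\label{lem:local}
\leavevmode
\begin{enumerate}
\item Let $p$ be a prime. If $f$ is $\ell$-solvable for some prime divisor $\ell\ne p$ of $r$, then $X^\wedge_p$ has a section.
\item The diagram $X_\Q$ has a section.
\end{enumerate}
\end{lemma}

\begin{remark}
Suppose that $F_\beta$ is a single edge. Then $X_\beta$ is $\CC^r$ minus the diagonal. \"Ozaydin's observation is that a Sylow $p$-subgroup of the symmetric group has a fixed point in this space unless $r$ is a power of $p$. Our substitute is the hyperplane $c_1+\dots+c_r=1$. It is invariant under the whole symmetric group, and it misses the diagonal in characteristic $\ell$. Its equation is linear, so it can be imposed on many overlapping edges at once and the solution set is still an affine space.
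\end{remark}

\section{Combining the Two Lemmas}\label{s:combine}

Sections at all primes and a rational section do not in general give an actual section, because they have to agree after rationalization. We obtain this agreement by putting them in different coordinates of $\CC^2$.

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
For a diagram $D$ of simply connected spaces, write $\widehat D=\prod_p D^\wedge_p$ and $MD=(\widehat D)_\Q$. By Theorems~\ref{t:holim} and~\ref{t:square},
\begin{equation}\label{eq:pullback}
\Gamma(Y)\text{ is the homotopy pullback of }\quad
\Gamma(Y_\Q)\longrightarrow\Gamma(MY)\longleftarrow\Gamma(\widehat Y).
\end{equation}

For every prime $p$, at least one of the two given prime divisors of $r$ is different from $p$. So Lemma~\ref{lem:local} provides points
\[
a\in\Gamma(X_\Q)\qquad\text{and}\qquad b\in\prod_p\Gamma(X^\wedge_p)=\Gamma(\widehat X).
\]
Let $a',b'\in\pi_0\Gamma(MX)$ be the classes of their images.

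Define maps of diagrams $i_1,i_2\colon X\to Y$ by $i_1(c)=(c,0)$ and $i_2(c)=(0,c)$. Let $q_1,q_2\colon X\times X\to X$ be the projections. Consider
\[
H\colon X\times X\times[0,1]\to Y,\qquad H(c,c',u)=\big((1-u)c,\;uc'\big).
\]
This map takes values in $Y$: at least one of $1-u$ and $u$ is nonzero, and the corresponding component is constant on no edge. It commutes with the maps in the diagrams. So $H$ is a homotopy of maps of diagrams from $i_1q_1$ to $i_2q_2$. The functor $\pi_0\Gamma(M-)$ sends objectwise weak equivalences to bijections, so it takes the same value on these two maps.

By Theorem~\ref{t:square}, the map $M(X\times X)\to MX\times MX$ is an objectwise weak equivalence. Hence some $z\in\pi_0\Gamma(M(X\times X))$ satisfies $(q_1)_*z=a'$ and $(q_2)_*z=b'$. It follows that
\[
(i_1)_*a'=(i_1q_1)_*z=(i_2q_2)_*z=(i_2)_*b'\qquad\text{in }\pi_0\Gamma(MY).
\]
Thus $(i_1)_*a\in\Gamma(Y_\Q)$ and $(i_2)_*b\in\Gamma(\widehat Y)$ map to the same path component of $\Gamma(MY)$. By \eqref{eq:pullback}, $\Gamma(Y)$ is nonempty. Lemma~\ref{lem:reduction} now gives the required map $g\colon K\to\CC^2=\R^4$.
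\end{proof}

\section{The Proof of the Local Disjunction Lemma}\label{s:local}

In this section, diagrams of $E_\infty$-algebras and maps between them are understood in the homotopy coherent ($\infty$-categorical) sense. In particular, a map of diagrams that is an equivalence at every $\beta$ has an inverse.

\subsection{From cochains to sections}

For a field $k$, the cochain algebras $C^*(X_\beta;k)$ form a diagram $C^*(X;k)$ of $E_\infty$-algebras over $k$, contravariant in $\beta$. An \textbf{augmentation} of such a diagram is a map from it to the constant diagram $k$.

\begin{lemma}\label{lem:aug}
If $C^*(X;\F_p)$ has an augmentation, then $X^\wedge_p$ has a section. If $C^*(X;\Q)$ has an augmentation, then $X_\Q$ has a section.
\end{lemma}

\begin{proof}
In the first case put $k=\overline{\F}_p$. Each $X_\beta$ has the homotopy type of a finite complex, so the natural map $C^*(X;\F_p)\otimes k\to C^*(X;k)$ is an equivalence. Hence $C^*(X;k)$ has an augmentation. In the second case put $k=\Q$.

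An augmentation of $C^*(X;k)$ is a point of the homotopy limit, over all $\beta$, of the mapping spaces $\Map(C^*(X_\beta;k),k)$. By Theorem~\ref{t:mandell}, these spaces form a diagram equivalent to $X^\wedge_p$ in the first case and to $X_\Q$ in the second. By Theorem~\ref{t:holim}, the homotopy limit is the space of sections.
\end{proof}

\subsection{Passing to characteristic \texorpdfstring{$\ell$}{l}}

Fix distinct primes $p$ and $\ell$ such that $\ell$ divides $r$ and $f$ is $\ell$-solvable. Let $\cO$ be the integral closure of $\Z_\ell$ in $\overline{\Q}_\ell$. It is a one-dimensional henselian local domain with residue field $\kappa=\overline{\F}_\ell$, and $p$ is invertible in it. We fix a field isomorphism $\overline{\Q}_\ell\cong\CC$ and thereby regard $\CC$ as the fraction field of $\cO$.

Consider the affine space over $\cO$ with coordinates $c_\tau$, $\tau\in F_\beta$. For each edge $e$, the equations $c_\tau=c_{\tau'}$ ($\tau,\tau'\in e$) define a closed subscheme. Let $\cX_\beta$ be the complement of the union of these subschemes. It is open in affine space, so it is smooth over $\cO$. By \eqref{eq:edges}, composition with $\rho_{\beta\alpha}$ defines morphisms $\cX_\alpha\to\cX_\beta$. We obtain a diagram of schemes $\cX$. The generic fibres form a diagram $\cX_\CC$ whose diagram of complex points is $X$.

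\begin{lemma}\label{lem:generic}
The restriction map $\Cet(\cX_\beta;\F_p)\to\Cet(\cX_{\beta,\CC};\F_p)$ is an equivalence.
\end{lemma}

\begin{proof}
Let $u\colon\Spec\CC\to\Spec\cO$ and $u'\colon\cX_{\beta,\CC}\to\cX_\beta$ be the inclusions. The scheme $\Spec\cO$ has two points, and its strictly henselian local rings are $\cO$ and $\CC$. The base change of $\Spec\CC$ to either ring is again $\Spec\CC$. Hence both stalks of $R^iu_*\F_p$ are $H^i_{\mathrm{et}}(\Spec\CC;\F_p)$, which is $\F_p$ for $i=0$ and zero for $i>0$. So the natural map $\F_p\to Ru_*\F_p$ is an isomorphism.

Since $\cX_\beta$ is smooth over $\cO$, Theorem~\ref{t:etale}(b) shows that $\F_p\to Ru'_*\F_p$ is an isomorphism too. The lemma follows by taking derived global sections.
\end{proof}

The hypothesis on $f$ enters through the special fibre. In the affine space over $\kappa$ with coordinates $c_\tau$, $\tau\in F_\beta$, let $A_\beta$ be the closed subscheme defined by
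\[
\sum_{\tau\in e}c_\tau=1\qquad\text{for all edges }e\text{ of }F_\beta .
\]

\begin{lemma}\label{lem:affine}
Each $A_\beta$ is isomorphic to an affine space over $\kappa$. The $A_\beta$ form a diagram of schemes $A$, and the inclusions define a map of diagrams $A\to\cX$.
\end{lemma}

\begin{proof}
The defining system is linear. It has a solution, by \eqref{eq:system} applied to an interior point of $\beta$. So $A_\beta$ is an affine space. By \eqref{eq:edges}, composition with $\rho_{\beta\alpha}$ maps $A_\alpha$ to $A_\beta$.

Suppose that at some point of $A_\beta$ all coordinates indexed by an edge had the same value $\lambda$. Then $1=r\lambda=0$, because $\ell$ divides $r$. So $A_\beta$ is disjoint from the subschemes that were removed, and it lies in $\cX_\beta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}, Part 1]
The maps of diagrams $\cX_\CC\to\cX\leftarrow A$ give the following maps of diagrams of $E_\infty$-algebras over $\F_p$:
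\[
C^*(X;\F_p)\ \xleftarrow{\ \simeq\ }\ \Cet(\cX_\CC;\F_p)\ \xleftarrow{\ \simeq\ }\ \Cet(\cX;\F_p)\ \longrightarrow\ \Cet(A;\F_p)\ \xleftarrow{\ \simeq\ }\ \F_p .
\]
The first arrow is the comparison map, an equivalence by Theorem~\ref{t:etale}(a). The second is an equivalence by Lemma~\ref{lem:generic}. The last is the unit map from the constant diagram, an equivalence by Lemma~\ref{lem:affine} and Theorem~\ref{t:etale}(c). Inverting these three arrows gives an augmentation of $C^*(X;\F_p)$. Now apply Lemma~\ref{lem:aug}.
\end{proof}

\subsection{The rational section}

\begin{proof}[Proof of Lemma~\ref{lem:local}, Part 2]
Put
\[
U_\beta=\{c\colon F_\beta\to\CC\mid c\text{ is injective on every edge}\}\ \subseteq\ X_\beta .
\]
By \eqref{eq:edges}, these spaces form a subdiagram $U$ of $X$. Each $U_\beta$ is the complement of finitely many complex hyperplanes, and the maps $U_\alpha\to U_\beta$ are restrictions of linear maps. By Theorem~\ref{t:formal}, $C^*(U;\Q)$ is equivalent to the diagram of cohomology algebras $H^*(U;\Q)$. Each $U_\beta$ is nonempty and connected, so projection to degree zero is an augmentation of $H^*(U;\Q)$. The composition
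\[
C^*(X;\Q)\longrightarrow C^*(U;\Q)\simeq H^*(U;\Q)\longrightarrow\Q
\]
is an augmentation of $C^*(X;\Q)$, and Lemma~\ref{lem:aug} applies.
\end{proof}

\appendix
\section{Tools from Homotopy Theory and \'Etale Cohomology}\label{s:tools}

Here we state the published results used in Sections~\ref{s:combine} and~\ref{s:local}.

The nerve of the poset of faces of a simplex $\beta$ is the barycentric subdivision of $\beta$. So our definition of $\Gamma(D)$ is the Bousfield--Kan formula for the homotopy limit of $D$.

\begin{theorem}[Homotopy limits, {\cite[Ch.~XI]{BK}}]\label{t:holim}
The space $\Gamma(D)$ is the homotopy limit of the diagram $D$. The functor $\Gamma$ takes objectwise weak equivalences to weak equivalences, and it commutes with products and with homotopy pullbacks.
\end{theorem}

We use functorial models for $p$-completion and rationalization, such as those of \cite{BK}. Both preserve simple connectivity. A simply connected space has \textbf{finite type} if all its integral homology groups are finitely generated.

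\begin{theorem}[Arithmetic square, {\cite{Sul74}, \cite[Ch.~V and VI]{BK}}]\label{t:square}
Let $Z$ be simply connected and of finite type, and put $\widehat Z=\prod_pZ^\wedge_p$. Then the natural square
\[
\begin{array}{ccc}
Z&\longrightarrow&\widehat Z\\
\downarrow&&\downarrow\\
Z_\Q&\longrightarrow&(\widehat Z)_\Q
\end{array}
\]
is a homotopy pullback. On simply connected spaces, $p$-completion and rationalization preserve weak equivalences, and they commute with finite products up to weak equivalence.
\end{theorem}

We write $\Map$ for the derived mapping space of $E_\infty$-algebras over $k$. For $k=\Q$ one may equally use commutative differential graded algebras and Sullivan's polynomial forms.

\begin{theorem}[Sullivan \cite{Sul77,BG}, Mandell \cite{Man}]\label{t:mandell}
Let $Z$ be simply connected and of finite type. The natural evaluation map
\[
Z\longrightarrow\Map\big(C^*(Z;k),k\big)
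\]
is a rationalization if $k=\Q$, and a $p$-completion if $k=\overline{\F}_p$.
\end{theorem}

For a scheme $V$, let $\Cet(V;\F_p)$ denote the derived global sections of the constant \'etale sheaf $\F_p$. This is an $E_\infty$-algebra, contravariantly functorial in $V$. The same construction for the constant sheaf on a manifold is naturally equivalent to the algebra of singular cochains; see \cite[App.~A]{Lur}.

\begin{theorem}[{\cite[Exp.~XI, XV, XVI]{SGA}}]\label{t:etale}
\leavevmode
\begin{enumerate}[(a)]
\item \emph{(Comparison.)} For a smooth complex variety $V$, the natural map $\Cet(V;\F_p)\to C^*(V(\CC);\F_p)$ is an equivalence.
\item \emph{(Smooth base change.)} Let $\pi\colon V\to S$ be smooth, let $u\colon T\to S$ be quasi-compact and quasi-separated, and let $u'\colon V\times_ST\to V$ be the projection. If $p$ is invertible on $S$, then the natural map $\pi^*Ru_*\F_p\to Ru'_*\F_p$ is an isomorphism.
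\item \emph{(Acyclicity.)} If $V$ is an affine space over an algebraically closed field of characteristic different from $p$, then the unit $\F_p\to\Cet(V;\F_p)$ is an equivalence.
\end{enumerate}
\end{theorem}

\begin{theorem}[Functorial formality, Cirici--Horel \cite{CH}]\label{t:formal}
Consider the category of complex varieties $V$ such that $H^n(V;\Q)$ is pure of weight $2n$ for every $n$, with all algebraic maps as morphisms. On this category, $V\mapsto C^*(V;\Q)$ and $V\mapsto H^*(V;\Q)$ are equivalent as functors to $E_\infty$-algebras. The category contains all complements of finite complex hyperplane arrangements.
\end{theorem}

Cirici and Horel state this as the formality of the functor of polynomial forms as a lax symmetric monoidal functor. The algebra structures are recovered from the monoidal structure through the diagonal maps $V\to V\times V$. The last sentence of the theorem follows from Brieskorn's result \cite{Bri} that the cohomology of an arrangement complement is generated by the forms $dh/h$, where $h$ runs over equations of the hyperplanes.

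\end{document}
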